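\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=1in,vmargin=1in]{geometry}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\ve}{\varepsilon}
\newcommand{\LA}{\langle}
\newcommand{\RA}{\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Critical norm blowup in dimension six]{Critical norm blowup for the six-dimensional energy-critical heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the critical norm diverges at every finite-time singularity of the energy-critical heat equation on $\R^6$, with no assumption on sign, symmetry, or size. This answers a question of Brezis and Cazenave in the borderline dimension. We also show that the outermost scale of a Type II singularity is at least $(T-t)^{5/4+o(1)}$, with equality for radial solutions. The proof adapts Waldron's weighted energy method for Yang-Mills flow.
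\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $u$ be a real-valued function on $\R^6\times(0,T)$. The energy-critical heat equation
\begin{equation}\tag{NLH}
u_t=\Delta u+|u|u
\end{equation}
is the gradient flow of the functional
$$E(u)=\int_{\R^6}\Big(\frac12|\nabla u|^2-\frac13|u|^3\Big)dx.$$
The rescaling $u\mapsto \ell^2u(\ell x,\ell^2t)$ preserves the equation, the energy, and the $L^3$ norm. The ground state is $W=(1+|x|^2/24)^{-2}$. By a \emph{solution} we mean a classical solution which is bounded on $\R^6\times J$ for each compact $J\subset(0,T)$. Background can be found in the book of Quittner and Souplet \cite{QS}.

For the general equation $u_t=\Delta u+|u|^{p-1}u$ on $\R^n$, the scale-invariant Lebesgue exponent is $q_c=n(p-1)/2$. If $q_c>1$, each $u_0\in L^{q_c}$ generates a unique maximal solution, whose supremum diverges if its lifespan $T$ is finite \cite{We,BC}. Brezis and Cazenave \cite[Open problem 7]{BC} asked whether $\|u(t)\|_{L^{q_c}}$ must diverge as well; see also \cite[OP 2.1]{QS}. Mizoguchi and Souplet \cite{MS} proved that it does whenever the blowup is of Type I, meaning that $(T-t)^{1/(p-1)}|u|$ stays bounded. By \cite{GK87,GMS}, this covers all $p<p_S=\frac{n+2}{n-2}$. Miura and Takahashi \cite{MT1,MT2} gave an affirmative answer for all $p>p_S$.

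At $p=p_S$, a steady state can shrink to a point without changing its critical norm, and the answer depends on the dimension. It is negative for $n=3,4,5$, by the constructions in \cite{dPMWZZ,Sc,dPMW}. For $n\ge7$, Wang and Wei \cite{WW} proved that blowup of nonnegative solutions is of Type I; see also \cite{CMR,KM}.

Six is the borderline dimension. Here Type II blowup does occur. Confirming a prediction of Filippas, Herrero, and Vel\'azquez \cite{FHV}, Harada \cite{Ha1} constructed a radial solution in which $W$ shrinks at the rate $(T-t)^{5/4}|\log(T-t)|^{-15/8}$ on top of the ODE solution $-1/(T-t)$. This background makes the critical norm diverge, so the example leaves the question open (see \cite[\S1.1]{MT1}). Classification results in dimension six have been obtained near the ground state by Harada \cite{Ha2}, and in radial symmetry by Jeong and Kim \cite{JK}.

Waldron \cite{Wa} met a similar borderline in four-dimensional Yang-Mills flow. He excluded finite-time bubbling by a weighted energy identity, which requires no knowledge of the bubbles. We carry his method over to (NLH), whose sign-changing steady states are unclassified, and obtain the following.

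\begin{thm}\label{main}
Let $u$ be the maximal solution of (NLH) with $u_0\in L^3(\R^6)$. If $T<\infty$, then
$$\lim_{t\to T}\|u(t)\|_{L^3}=\infty,\qquad\qquad \int_{T/2}^T\int_{\R^6}u_t^2\,dx\,dt=\infty.$$
\end{thm}

\begin{cor}\label{maincor}
$(a)$ If $u_0\in\dot H^1(\R^6)$, then either $T=\infty$ or $E(u(t))\to-\infty$. In particular, every solution which is bounded in $\dot H^1$ is global.

$(b)$ The lifespan $T:L^3(\R^6)\to(0,\infty]$ is continuous.
\end{cor}

Both statements follow from a description of each singular point. Call $a\in\R^6$ a \emph{blowup point} if $u$ is unbounded near $(a,T)$, and a \emph{Type II point} if $(T-t)u$ is unbounded near $(a,T)$. Following \cite{Wa}, define the \emph{concentration scale} at $a$ by
\begin{equation}\label{lambdadef}
\lambda(t)=\sup\Big\{|x-a| \ :\ t\le t'<T,\ \ |x-a|\le\tfrac14\sqrt{T-t'},\ \ |x-a|^2|u(x,t')|\ge\tfrac14\Big\},
\end{equation}
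where $\sup\emptyset=0$. For a single shrinking copy of $W$, this is a fixed multiple of its width.

\begin{thm}\label{structure}
Let $u$ be any solution of (NLH), and let $a$ be a blowup point at time $T<\infty$.

$(a)$ There is a sign $\kappa=\pm1$ such that, locally uniformly in $y\ne0$,
$$(T-t)\,u\big(a+y\sqrt{T-t},t\big)\longrightarrow\kappa\qquad(t\to T).$$

$(b)$ If $a$ is a Type II point, then $(T-t)^{5/4+o(1)}\le\lambda(t)=o(\sqrt{T-t})$.

$(c)$ If $a$ is a Type II point and $u$ is radial about $a$, then $\lambda(t)=(T-t)^{5/4+o(1)}$.
\end{thm}

Thus a bubble can collapse in finite time only on top of an ODE singularity. The exponent in $(b)$ is optimal, by $(c)$ and Harada's example. Since $\lambda$ sees only the outermost scale of a cluster of bubbles, we do not obtain an upper bound on $\|u(t)\|_{L^\infty}$. Domains with boundary are not treated.

The weighted identity is derived in \S\ref{stresssec}, and the argument is outlined in \S\ref{ideasec}. In \S\ref{epssec} we collect consequences of the Giga-Kohn monotonicity formula. The neck is estimated in \S\ref{decaysec} and the core in \S\ref{staticsec}. These estimates are combined in \S\ref{proofsec} to give Theorem \ref{technical}, from which the results above are deduced.

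\section{Stress-energy identities}\label{stresssec}

Write $r=|x|$ and $u_i=\partial_iu$. Since the nonlinearity is $C^{1,1}$, the functions $u$, $u_i$, $u_t$ have two continuous space derivatives and one continuous time derivative, bounded on compact time intervals. Higher derivatives are taken in the sense of distributions.

The energy density $e_0=\frac12|\nabla u|^2-\frac13|u|^3$ satisfies
\begin{equation}\label{e0}
\partial_te_0+u_t^2=\partial_i(u_tu_i),\qquad\qquad u_tu_i=\partial_j(u_iu_j-\delta_{ij}e_0).
\end{equation}
Unlike its Yang-Mills counterpart, the tensor on the right is not traceless. We correct this in the manner of Callan, Coleman, and Jackiw \cite{CCJ}. By (NLH), we have $\Delta(u^2)=2|\nabla u|^2+2uu_t-2|u|^3$. Put
$$e=6e_0-\Delta(u^2)=|\nabla u|^2-2uu_t,\qquad\qquad S_{ij}=6u_iu_j-\delta_{ij}|\nabla u|^2.$$
Then (\ref{e0}) gives
$$6\,\partial_te_0+6u_t^2=\partial_i\partial_j(6u_iu_j)-\Delta\big(|\nabla u|^2-2uu_t+\Delta(u^2)\big).$$
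Subtracting $\partial_t\Delta(u^2)=\Delta(2uu_t)$, we arrive at
\begin{equation}\label{pointwise}
\partial_te+6u_t^2=\partial_i\partial_jS_{ij}-\Delta^2(u^2).
\end{equation}
The tensor $S$ is traceless, and the nonlinearity no longer appears.

Fix a smooth cutoff $0\le\chi\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let
$$\phi_R=r^2\chi(r/R),\qquad\qquad Q_R(t)=\int\phi_R\,e\,dx.$$
Testing (\ref{pointwise}) with $\phi_R$ gives the weighted energy identity
\begin{equation}\label{weighted}
Q_R'+6\int\phi_Ru_t^2\,dx=F_R(u):=\int\big(S_{ij}\partial_i\partial_j\phi_R-u^2\Delta^2\phi_R\big)dx.
\end{equation}
The last integrand vanishes on $B_R$, so the quadratic form $F_R$ obeys
\begin{equation}\label{fluxbound}
|F_R(v)|\le C\int_{R\le r\le2R}\big(|\nabla v|^2+R^{-2}v^2\big)dx.
\end{equation}
Since $\int\Delta^2\phi_R\,dx=0$, for any $b\in\R$ we have
\begin{equation}\label{split}
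\begin{gathered}
F_R(u)=F_R(u-b)+2bM_R,\\
M_R:=-\int(u-b)\Delta^2\phi_R\,dx=\int(|u|u-u_t)\Delta\phi_R\,dx.
\end{gathered}
\end{equation}
Note that $\Delta\phi_R=12$ on $B_R$.

The exponent $5/4$ will come from the weight $r^4$. We have $\partial_i\partial_jr^4=4r^2\delta_{ij}+8x_ix_j$ and $\Delta^2r^4=384$, so
\begin{equation}\label{quartic}
\begin{split}
S_{ij}\partial_i\partial_jr^4-u^2\Delta^2r^4&=48(x\cdot\nabla u)^2-8r^2|\nabla u|^2-384u^2\\
&\le40r^2|\nabla u|^2-384u^2,
\end{split}
\end{equation}
with equality if $u$ is radial.

\subsection{Idea of the proof}\label{ideasec}
This subsection is heuristic and is not used later. Suppose that $u$ is concentrated at a scale $\lambda\ll\sqrt{T-t}$, so that $Q_R$ is comparable to $\lambda^2$. Outside the core, $u$ is close to $\kappa/(T-t)$ for some $\kappa\in\{0,\pm1\}$. For $R$ suitably placed in the neck, (\ref{weighted}) and (\ref{split}) read
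$$Q_R'\approx\frac{24\kappa}{T-t}\int_{B_R}|u|u\,dx-6\int_{B_R}r^2u_t^2\,dx.$$
The core is nearly static, so (\ref{quartic}) gives $48\int_{B_R}u^2\le5Q_R$ up to a small error. The first term therefore cannot make $\lambda$ decay faster than $(T-t)^{5|\kappa|/4}$.

The second term is handled by Waldron's argument. In the neck, $u_t$ decays like $r^{-4}$, so the weight $r^2$ may be replaced by $\lambda^2|\log\lambda|$. If $\lambda$ falls from $\beta^i$ to $\beta^{i+1}$ faster than the first term allows, the solution must then dissipate energy $c/i$. The harmonic series diverges, so such steps have density zero. For $\kappa=0$, this is incompatible with $\lambda\le\sqrt{T-t}$.

Two further points differ from \cite{Wa}. The energy $E$ is not bounded below, so the dissipation is charged to the Giga-Kohn energy instead. Also, just after the scale has dropped, the neck may still carry a large constant mode. In place of Waldron's induction on scales, we bound its total effect by the square root of the same weighted dissipation; see (\ref{xisum}).

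\section{$\epsilon$-regularity}\label{epssec}

After translating and rescaling, we assume from now on that $u$ is a solution on $\R^6\times(-4,0)$ and that $a=0$. Constants may depend on $u$; those of Lemma \ref{morrey} depend only on a bound for $\|u(-2)\|_{C^1}$. The material of this section goes back to Giga and Kohn \cite{GK85,GK87,GK89}; compare also the tangent flow analysis of Wang and Wei \cite{WW}.

For $z=(x_0,t_0)$ with $-1\le t_0\le0$, and $0<\ell^2\le t_0+2$, put
$$s=-2\log\ell,\qquad w(y,s)=\ell^2u(x_0+\ell y,t_0-\ell^2),\qquad\LA f\RA=\int f\exp(-|y|^2/4)\,dy.$$
Then
\begin{equation}\label{weq}
w_s=\Delta w-\tfrac12y\cdot\nabla w-w+|w|w.
\end{equation}
Since $w$ exists for all large $s$, the energy $\E_z(\ell)=\LA\frac12|\nabla w|^2+\frac12w^2-\frac13|w|^3\RA$ satisfies
\begin{equation}\label{GK}
\begin{gathered}
\frac{d}{ds}\E_z=-\LA w_s^2\RA,\qquad\E_z\ge0,\qquad\LA w^2\RA\le C\E_z^{2/3},\\
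\LA|\nabla w|^2+w^2\RA=6\E_z+\frac d{ds}\LA w^2\RA
\end{gathered}
\end{equation}
(see \cite[Propositions 2.1, 2.2]{GK87} and \cite[Proposition 23.8]{QS}). In particular, $\E_z(\ell)$ is nondecreasing in $\ell$, and evaluation at time $-2$ shows that $\E_z(\ell)\le C$.

For $z=(x_0,0)$ and a time interval $J\subset[-1,0)$, let $\omega_{x_0}(J)$ be the integral of $\LA w_s^2\RA$ over the corresponding interval of $s$. This defines a measure without atoms, of total mass at most $C$. We write $\omega=\omega_0$.

\begin{lemma}\label{morrey}
Let $0<\ell\le\frac12$, $B=B_\ell(x_0)$, and $J=[t_1,t_2]\subset[-\frac12,-\ell^2]$. Then
\begin{gather}
\tag{$a$}\sup_{t\in J}\int_Bu^2\le C\ell^2,\qquad\int_J\int_B\big(|\nabla u|^2+|u|^3\big)\le C(|J|+\ell^2),\\
\tag{$b$}\int_J\int_Bu_t^2\le C\omega_{x_0}(J)+C\,\frac{\ell^2(|J|+\ell^2)}{t_2^2}.
\end{gather}
\end{lemma}

\begin{proof}
For $t\in J$, take $z=(x_0,t+\ell^2)$. The first bound follows from $\LA w^2\RA\le C$. Integrating the last identity of (\ref{GK}) between the scales $\ell$ and $\sqrt2\ell$, and using $\E_z\ge0$ for the cubic term, gives the second bound on $[t-\ell^2,t]$. Covering $J$ by such intervals proves $(a)$. For $(b)$, take $z=(x_0,0)$ and combine $(a)$ with
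\begin{equation}\label{ut}
u_t=t^{-2}w_s+|t|^{-1}\big(u+\tfrac12(x-x_0)\cdot\nabla u\big),\qquad t^{-4}\,dx\,dt=dy\,ds.\qedhere
\end{equation}
\end{proof}

Covering $\R^6$ by balls, we deduce from $(a)$ that
\begin{equation}\label{tails}
\int_s^{s+1}\big\LA(1+|y|^4)(|\nabla w|^2+w^2+|w|^3)\big\RA\le C\qquad(t_0\ge-\tfrac14,\ s\ge2).
\end{equation}

\begin{lemma}\label{pick}
There exists $\eta_0>0$ as follows. Suppose that $-10^{-2}\le t<0$ and $|t||u(x,t)|\ge\frac14$, and put $\ell=|u(x,t)|^{-1/2}$. Then $\E_z(\ell)\ge\eta_0$ for some $z=(x',t')$ with $t'\le0$, $|x'-x|\le2\ell$, and $|t'-t|\le2\ell^2$.
\end{lemma}

\begin{proof}
We use the usual doubling argument (cf.\ \cite{PQS}). If $|u|>4\ell^{-2}$ somewhere in $B_\ell(x)\times[t-\ell^2,t]$, move to that point and repeat. The scale is at least halved at each move, and $u$ is bounded up to time $t$. Hence we stop at a point $(x_*,t_*)$, with $|x_*-x|\le2\ell$ and $0\le t-t_*\le2\ell^2$, such that
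$$|u(x_*,t_*)|=\ell_*^{-2}\ge\ell^{-2},\qquad|u|\le4\ell_*^{-2}\ \text{ on }B_{\ell_*}(x_*)\times[t_*-\ell_*^2,t_*].$$
Interior estimates give $|\nabla u(\cdot,t_*)|\le C\ell_*^{-3}$ on $B_{\ell_*/2}(x_*)$. Let $z=(x_*,t_*+\ell_*^2/4)$, noting that $\ell_*^2/4\le|t|$. Then $\LA w^2\RA\ge c$ at the scale $\ell_*/2$, and (\ref{GK}) gives the claim.
\end{proof}

\begin{prop}\label{epsreg}
Let $u_k(x,t)=\Lambda_k^2u(\Lambda_kx,t_k+\Lambda_k^2t)$, where $\Lambda_k\to0$ and $0\ge t_k\to0$. Suppose that $\bar t<\liminf|t_k|/\Lambda_k^2$ and
\begin{equation}\label{small}
\lim_{\ell\to0}\,\limsup_{k\to\infty}\ \ell^{-2}\int_{\bar t-\ell^2}^{\bar t}\int_{B_\ell(\bar x)}\big(|\nabla u_k|^2+\ell^{-2}u_k^2\big)=0.
\end{equation}
Then, for large $k$, the $u_k$ are uniformly bounded in a fixed neighborhood of $(\bar x,\bar t)$.
\end{prop}

\begin{proof}
Otherwise, along a subsequence, $|u_k|\to\infty$ at points tending to $(\bar x,\bar t)$. By Lemma \ref{pick} and scale invariance, there are centers $z_k\to(\bar x,\bar t)$ at which the energy of $u_k$ satisfies
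$$\eta_0\le\E_{z_k}\le\LA|\nabla w|^2+w^2\RA$$
at all scales above some $\ell_k\to0$. Fix $\ell>0$, and integrate over the unit interval of $s$ ending at $-2\log\ell$. By (\ref{tails}), the region $|y|\ge Y$ contributes at most $\eta_0/2$, for some $Y\ge1$ independent of $\ell$ and $k$. For large $k$, the remaining region contributes at most $CY^4$ times the quantity in (\ref{small}) at radius $3Y\ell$. This is a contradiction for small $\ell$.
\end{proof}

In the rest of this section, $w$ is centered at $z=(0,0)$.

\begin{prop}\label{tangent}
There exists $\kappa\in\{0,\pm1\}$ such that $w(\cdot,s)\to\kappa$ in $C^2_{loc}(\R^6\setminus\{0\})$ as $s\to\infty$.
\end{prop}

\begin{proof}
Multiplying (\ref{weq}) by $w$, $|y|^2w$, and $y\cdot\nabla w$, we get
\begin{align*}
\LA w_sw\RA&=\LA-|\nabla w|^2-w^2+|w|^3\RA,\\
\LA w_s|y|^2w\RA&=6\LA w^2\RA+\big\LA|y|^2\big(-|\nabla w|^2-\tfrac32w^2+|w|^3\big)\big\RA,\\
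\LA w_s\,y\cdot\nabla w\RA&=\LA2|\nabla w|^2+3w^2-2|w|^3\RA+\big\LA|y|^2\big(-\tfrac14|\nabla w|^2-\tfrac14w^2+\tfrac16|w|^3\big)\big\RA.
\end{align*}
These combine into the Pohozaev identity of Giga and Kohn,
$$\LA|y|^2|\nabla w|^2\RA=-12\big\LA w_s\big(y\cdot\nabla w+2w-\tfrac16|y|^2w\big)\big\RA.$$
By (\ref{tails}) and the finiteness of $\omega$, it follows that $\int_s^{s+1}\LA|y|^2|\nabla w|^2+w_s^2\RA\to0$.

Let $s_k\to\infty$. The translates $w(\cdot,s_k+\cdot)$ are bounded in $H^1_{loc}(\R^6\times\R)$. A subsequence therefore converges in $L^2_{loc}$ to a constant $\kappa$, with gradients tending to zero in $L^2_{loc}$ away from $y=0$. By Proposition \ref{epsreg} with $t_k=0$, and interior estimates, the convergence is locally $C^2$ away from $y=0$. Then (\ref{weq}) gives $|\kappa|\kappa=\kappa$. The set of such constants is discrete and $w$ is continuous in $s$, so the limit does not depend on the sequence.
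\end{proof}

\begin{lemma}\label{density}
Let $\Theta=\lim_{\ell\to0}\E_{(0,0)}(\ell)$.

$(a)$ If $0$ is a blowup point, then $\Theta>0$.

$(b)$ If $0$ is a Type II point, then $\Theta\ge E(W)=\frac{192}5\pi^3$.
\end{lemma}

\begin{proof}
Monotonicity, and continuity in $z$ at a fixed scale, give
\begin{equation}\label{usc}
\limsup_{z\to(0,0),\ \ell\to0}\E_z(\ell)\le\Theta.
\end{equation}

$(a)$ If $\Theta=0$, then $|t||u|\le\frac14$ near $(0,0)$, by Lemma \ref{pick}. After rescaling, this holds on $\bar B_1\times[-1,0)$. For small $c>0$, the function $H=\frac12\big(|t|+c(1-r^2)^2\big)^{-1}$ satisfies $H_t-\Delta H\ge H^2$ there, and it dominates $|u|$ on the parabolic boundary. Hence $|u|\le H$, and $0$ is not a blowup point.

$(b)$ Choose $(x_k,t_k)\to(0,0)$ such that $\ell_k^2=|u(x_k,t_k)|^{-1}=o(|t_k|)$. Repeat the doubling argument with the cylinders enlarged by a factor tending slowly to infinity. We may then assume that the rescalings of $u$ by $\ell_k$ about $(x_k,t_k)$ converge to a solution $v$ on $\R^6\times(-\infty,0]$, with $|v|\le4$ and $|v(0,0)|=1$. Lemma \ref{morrey}$b$, with $x_0=x_k$, gives $\iint v_t^2\le C$.

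By uniqueness of bounded solutions, $A_j=\sup_{t\le-j}\|v(t)\|_{L^\infty}$ is positive. Rescale $v$ by $A_j^{-1/2}$ about a point of $\{t\le-j\}$ where $|v|\ge A_j/2$. Since $\iint_{t\le-j}v_t^2\to0$, a subsequence converges to a steady state $U\ne0$.

By a diagonal argument, $U$ is a $C^1_{loc}$ limit of rescalings of $u$, with centers tending to $(0,0)$ and scales tending to zero. Lemma \ref{morrey}$a$ shows that $U\in\dot H^1$. By (\ref{tails}) and (\ref{usc}), the averages over unit intervals of $s$ of
$$\int\Big(\frac12|\nabla U|^2+\frac{U^2}{2\ell^2}-\frac13|U|^3\Big)\exp(-r^2/4\ell^2)\,dx$$
are at most $\Theta$. Letting $\ell\to\infty$ gives $E(U)\le\Theta$. Finally, the sharp Sobolev inequality gives $E(U)\ge E(W)=\frac16\int W^3=\frac{192}{5}\pi^3$.
\end{proof}

\section{Decay estimates}\label{decaysec}

Let
$$\mu(t)=\max\big\{|x|\ :\ |x|\le\tfrac14\sqrt{|t|},\ \ |x|^2|u(x,t)|\ge\tfrac14\big\},$$
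with $\mu(t)=0$ if the set is empty. This function is upper semicontinuous, and the scale (\ref{lambdadef}) is $\lambda(t)=\sup_{t'\ge t}\mu(t')$. Proposition \ref{tangent} implies
\begin{equation}\label{subparabolic}
\lambda(t)=o\big(\sqrt{|t|}\big).
\end{equation}

\begin{defn}
Let $I=[t_0,t_0+\ell^2]$ and $I^*=[t_0-\ell^2,t_0+\ell^2]$. For $\Lambda>0$, we call the pair $(I,\Lambda)$ \emph{admissible} if
$$I^*\subset[-\tfrac12,-256\ell^2],\qquad\lambda(t_0-\ell^2)\le\Lambda,\qquad\ve:=\Lambda/\ell\le10^{-3}.$$
In this case we write
$$\delta_0^2=\int_{I^*}\int_{B_{4\Lambda}}u_t^2,\qquad\qquad\delta^2=\int_{I^*}\int_{B_{4\ell}}u_t^2.$$
\end{defn}

For an admissible pair, Lemma \ref{morrey}$b$ gives $\delta_0\le\delta\le C$, and the definition of $\lambda$ gives
\begin{equation}\label{neck}
r^2|u|\le\tfrac14\qquad\text{on }\{\Lambda\le r\le4\ell\}\times I^*.
\end{equation}
The next theorem is the analogue of the neck estimates in \cite[\S5]{Wa}.

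\begin{thm}\label{decay}
Let $(I,\Lambda)$ be admissible. For $3\Lambda\le r\le\ell$ and $t\in I$,
\begin{gather}
\tag{$a$}|u|+r^2|u_t|\le C\Big(\frac{\Lambda^2}{r^4}+\frac1{\ell^2}\Big),\qquad|\nabla u|\le C\Big(\frac{\Lambda^2}{r^5}+\frac1{\ell^3}\Big),\\
\tag{$b$}\Big(\int_Iu_t^2\,dt\Big)^{1/2}\le C\Big((\delta_0+\ve\delta)\frac\Lambda{r^4}+\frac\delta{\ell^3}\Big).
\end{gather}
\end{thm}

Both parts follow from one comparison lemma.

\begin{lemma}\label{barrier}
Let $0<\ve\le10^{-3}$ and $\ve^2\le A\le2\ve$. Let $g\ge0$ be a Lipschitz function on $\{2\ve\le r\le2\}\times[t_1,t_2]$ which satisfies, weakly,
$$(\partial_t-\Delta)g\le V(r)g,\qquad0\le V\le\frac1{2r^2}.$$
Assume that $g\le r^{-3}$ everywhere, and that $g\le A\ve^{-4}$ at $r=2\ve$. Then
\begin{equation}\tag{$a$}
g\le C\big(A\ve^{-1/4}r^{-15/4}+r^{-1/4}\big)\qquad(t\ge t_1+\tfrac1{20}).
\end{equation}
If also $V\le C_1r^{-2}(\ve/r+r)$, then, with $C$ depending on $C_1$,
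\begin{equation}\tag{$b$}
g\le C\big(Ar^{-4}+1\big)\qquad(t\ge t_1+\tfrac1{10}).
\end{equation}
\end{lemma}

\begin{proof}
Take $t_1=0$. Since $-\Delta r^{-\theta}=\theta(4-\theta)r^{-\theta-2}$, both $r^{-1/4}$ and $r^{-15/4}$ are supersolutions. Let
$$H_1=r^{-1/4}(r^2+t/4)^{-11/8}.$$
The function $\theta=-r\partial_r\log H_1$ lies in $[\frac14,3]$ and is nondecreasing in $r$. Hence
$$r^2(\partial_t-\Delta)H_1\ge\big(\theta(4-\theta)-\tfrac{11}{32}\big)H_1\ge\tfrac12H_1,$$
so $H_1$ is a supersolution too. It equals $r^{-3}$ at $t=0$, and is at most $Cr^{-1/4}$ for $t\ge\frac1{20}$. The comparison principle gives $(a)$.

For $(b)$, let $\zeta(t)$ be a cutoff which vanishes for $t\le\frac1{20}$ and equals $1$ for $t\ge\frac1{10}$. By $(a)$,
$$(\partial_t-\Delta)(\zeta g)\le Cr^{-2}\big(A\ve^{3/4}r^{-19/4}+A\ve^{-1/4}r^{-11/4}+\ve r^{-5/4}+r^{3/4}\big)\le-C\Delta H_2,$$
where
$$H_2=Ar^{-4}\big(2-(\ve/r)^{3/4}\big)+A\ve^{-1/4}r^{-11/4}+\ve r^{-5/4}+\big(3-r^{3/4}\big).$$
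As $H_2\ge Ar^{-4}+1$, comparison gives $\zeta g\le CH_2$. Since $\ve^2\le A\le2\ve$, the two middle terms of $H_2$ are at most $C(Ar^{-4})^{11/16}$ and $(Ar^{-4})^{5/16}$. Therefore $H_2\le C(Ar^{-4}+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{decay}]
Rescale and translate so that $\ell=1$, $\Lambda=\ve$, and $I^*=[-1,1]$. By (\ref{neck}), Lemma \ref{barrier}$a$ applies to $g=|u|$ with $A=\ve^2$. It gives
\begin{equation}\label{potential}
r^2|u|\le C\big((\ve/r)^{7/4}+r^{7/4}\big)\le C(\ve/r+r)\qquad(2\ve\le r\le2,\ t\ge-\tfrac9{10}).
\end{equation}
Part $(b)$ of the Lemma now gives $|u|\le C(\ve^2r^{-4}+1)$ for $t\ge-\frac45$. Interior estimates on cylinders of radius $r/4$ give the stated bound on $u_t$.

For the gradient, let $\zeta$ be a product of standard cutoffs, supported in $\{2\ve\le r\le2,\ t\ge-\frac12\}$ and equal to $1$ on $\{3\ve\le r\le1,\ t\ge0\}$. On its support we have $|\nabla u|\le Cr^{-3}$, by (\ref{neck}). Together with the bound on $u$, this gives
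$$|(\partial_t-\Delta)(\zeta u)|\le C\big(\ve^4(r+\ve)^{-8}+1\big).$$
The heat kernel $G$ satisfies $\int_0^\infty|\nabla G(x,t)|\,dt=C|x|^{-5}$. By Duhamel's formula,
$$|\nabla(\zeta u)(x,t)|\le C\int_{B_2}\frac{\ve^4(|y|+\ve)^{-8}+1}{|x-y|^5}\,dy\le C(\ve^2r^{-5}+1).$$
This proves $(a)$.

The function $v=u_t$ solves $v_t=\Delta v+2|u|v$. For $-\frac12\le t\le0$, put
$$g(x,t)=\Big(\int_t^{t+1}v(x,t')^2\,dt'\Big)^{1/2}.$$
Kato's inequality gives $(\partial_t-\Delta)g\le Vg$, where $V(r)$ is the supremum of $2|u|$ over $\partial B_r\times[-\frac12,1]$. By (\ref{neck}) and (\ref{potential}), $V$ satisfies both hypotheses of Lemma \ref{barrier}. For $2\ve\le r\le2$, the local maximum estimate reads
$$v(x,t)^2\le Cr^{-8}\int_{t-r^2/16}^t\int_{B_{r/4}(x)}v^2.$$
Integrating it in time, we find $g\le C\delta r^{-3}$, and $g\le C\delta_0\ve^{-3}$ at $r=2\ve$. We may assume $\delta>0$. Applying Lemma \ref{barrier}$b$ to $g/C\delta$, with $A=\ve(\delta_0/\delta+\ve)$, and setting $t=0$ gives $(b)$.
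\end{proof}

\section{Static limits}\label{staticsec}

We now look at scales far below $\sqrt{|t|}$. Throughout this section,
$$u_k(x,t)=\Lambda_k^2u(\Lambda_kx,t_k+\Lambda_k^2t),\qquad t_k\to0,\qquad0<\Lambda_k^2=o(|t_k|).$$

\begin{lemma}\label{static}
After passing to a subsequence, there exist a steady state $U\in\dot H^1(\R^6)$, possibly zero, and a measure $\nu$ on $\R^6$ of mass at most $C$, with the following properties.

$(a)$ We have $|\nabla u_k|^2dx\,dt\rightharpoonup\nu\otimes dt$, and $\partial_tu_k\to0$ in $L^2_{loc}(\R^6\times\R)$.

$(b)$ Locally uniformly in $t\in\R$, we have $u_k(t)\to U$ in $L^2_{loc}$, and $\int\phi\,e(u_k)\,dx\to\int\phi\,d\nu$ for each $\phi\in C_c^\infty(\R^6)$.

$(c)$ Away from the atoms of $\nu$, the convergence $u_k\to U$ is locally $C^1$.
\end{lemma}

\begin{proof}
By Lemma \ref{morrey}, for each fixed $L$ and all large $k$,
$$\sup_{|t|\le L^2}\int_{B_L}u_k^2+\int_{-L^2}^{L^2}\int_{B_L}|\nabla u_k|^2\le CL^2,\qquad\int_{-L^2}^{L^2}\int_{B_L}(\partial_tu_k)^2=o(1).$$
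Here we used $\omega([2t_k,0))\to0$. Rellich's theorem gives the convergence of $u_k(t)$ to a time-independent weak solution $U$. It satisfies $\int|\nabla U|^2\le C$ and $\int_{B_L}U^2\le CL^2$, so $U\in\dot H^1$.

By (\ref{e0}),
$$\frac d{dt}\int\phi\,e(u_k)\,dx=-\int\partial_tu_k\,\big(6\phi\,\partial_tu_k+6\nabla\phi\cdot\nabla u_k+2u_k\Delta\phi\big)dx,$$
which tends to zero in $L^1_{loc}(\R)$. Also, $e(u_k)-|\nabla u_k|^2\to0$ in $L^1_{loc}(\R^6\times\R)$. Hence any weak limit of $|\nabla u_k|^2dx\,dt$ has the form $\nu\otimes dt$, and $(a)$ and $(b)$ follow.

Since $U\in L^3$, H\"older's inequality gives $\ell^{-2}\int_{B_\ell(\bar x)}U^2\to0$ as $\ell\to0$. Thus (\ref{small}) holds whenever $\nu(\{\bar x\})=0$, and $(c)$ follows from Proposition \ref{epsreg}.
\end{proof}

We call $(U,\nu)$ a \emph{static limit} along $(t_k,\Lambda_k)$. It is unchanged if $t_k$ is shifted by $O(\Lambda_k^2)$.

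\begin{lemma}\label{moment}
There exist $c_0,C_0>0$, depending only on $u$, such that the following hold for every $\gamma>0$.

$(a)$ If $\lambda(t_k+\bar t\Lambda_k^2)\le\gamma\Lambda_k$ for a fixed $\bar t$ and all large $k$, then
$$|U|\le C\gamma^2r^{-4}\ \text{ and }\ \nu\le C\gamma^4r^{-10}dx\ \text{ on }\{r>3\gamma\},\qquad\quad\int r^2d\nu\le C_0\gamma^2.$$

$(b)$ If $\gamma\Lambda_k\le\mu(t_k)\le\Lambda_k$, then $\int r^2d\nu\ge c_0\gamma^2$.
\end{lemma}

\begin{proof}
For $(a)$, apply Theorem \ref{decay}$a$ with $\Lambda=\gamma\Lambda_k$, $\ell=L\Lambda_k$, and $I^*$ beginning at $t_k+\bar t\Lambda_k^2$. Let $k\to\infty$, and then $L\to\infty$. This gives the pointwise bounds, because $U$ and $\nu$ do not depend on time. The last bound follows since $\nu$ has mass at most $C$.

For $(b)$, it suffices to find $c_0>0$ such that, for all $t$ near $0$ with $\mu=\mu(t)>0$,
$$\int_t^{t+\mu^2}\int_{\mu/2\le r\le2\mu}|\nabla u|^2\ge4c_0\mu^2.$$
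If there were none, some static limit along a sequence $(t_k',\mu(t_k'))$ would have $\nu=0$ on $\{\frac12<r<2\}$. On this annulus $U$ would be a constant steady state, hence zero, and the convergence would be locally uniform. But the rescaled solutions have modulus at least $\frac14$ somewhere on $\partial B_1\times\{0\}$.
\end{proof}

\begin{defn}
A \emph{profile} is a static limit along a sequence with $\lambda(t_k)\le\Lambda_k$.
\end{defn}

\begin{prop}\label{sharp}
Every profile satisfies
$$12\int U^2dx\le\frac54\int r^2d\nu,$$
with equality if $u$ is radial.
\end{prop}

\begin{proof}
Test the identity (\ref{pointwise}) for $u_k$ with $r^4\chi(r/L)$, where $L>3$, and integrate over $0\le t\le1$. The left side tends to zero, by Lemma \ref{static}. On the right, the annulus $L\le r\le2L$ contributes $O(L^{-2})$ in the limit, by Lemma \ref{moment}$a$ with $\gamma=1$. Using (\ref{quartic}) on $B_L$, we obtain
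$$0\le40\int_{B_L}r^2d\nu-384\int_{B_L}U^2dx+O(L^{-2}),$$
with equality in the radial case. Now let $L\to\infty$.
\end{proof}

\section{Proof of the main theorems}\label{proofsec}

Let $\kappa$ be as in Proposition \ref{tangent}, and fix a unit vector $\mathbf n$. To an admissible pair $(I,\Lambda)$ we associate the cutoff radius $R=\ve^{2/5}\ell$ and the quantities
\begin{gather*}
q(t)=\Lambda^{-2}\Big(Q_R(t)+\frac{2\kappa}{|t|}\int u\,\Delta\phi_R\,dx\Big),\qquad m(t)=\Lambda^{-2}\int_{B_R}|u|u\,dx,\\
\xi=\ell^2\sup_{t\in I}\Big|u(R\mathbf n,t)-\frac\kappa{|t|}\Big|.
\end{gather*}

\begin{prop}\label{box}
Let $(I,\Lambda)$ be admissible. For $t\in I$ and $3\le K\le R/\Lambda$,
\begin{gather}
\tag{$a$}\Big|q'+\frac6{\Lambda^2}\int\phi_Ru_t^2\,dx-\frac{24\kappa}{|t|}m\Big|\le C\ell^{-2}\big(\ve^{2/5}+\xi\big),\\
\tag{$b$}\Lambda^{-2}\int_I\int\phi_Ru_t^2\le C\big(\delta_0^2|\log\ve|+\ve\big),\\
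\tag{$c$}\big|q-\Lambda^{-2}Q_{K\Lambda}\big|+\Big|m-\Lambda^{-2}\int_{B_{K\Lambda}}|u|u\,dx\Big|\le C\big(K^{-2}+\ve^{2/5}\big),\\
\tag{$d$}\operatorname*{osc}_{\{R\le r\le2R\}\times I}u\le C\ell^{-2}\big(\delta+\ve^{1/4}\big).
\end{gather}
\end{prop}

\begin{proof}
Rescale so that $\ell=1$. Then $\Lambda=\ve$, $R^5=\ve^2$, and $|t|\ge256$ on $I$. Theorem \ref{decay}$a$ gives
\begin{equation}\label{lip}
|u|+|\nabla u|\le C\qquad(R\le r\le1).
\end{equation}
Let $b=u(R\mathbf n,t)$, so that $|u-b|\le CR$ for $R\le r\le2R$. From (\ref{fluxbound}) and the first expression for $M_R$ in (\ref{split}),
$$|F_R(u-b)|\le CR^6,\qquad|M_R|\le CR^5=C\ve^2.$$
Let $h=\int u\Delta\phi_R\,dx$. The second expression for $M_R$ gives
$$M_R+h'=12\int_{B_R}|u|u\,dx+O(R^6).$$
Using Lemma \ref{morrey}$a$ on $B_{3\ve}$ and Theorem \ref{decay}$a$ outside it, we also have $|h|\le C(\ve^4+\ve^2R^2+R^6)\le CR^6$. Now (\ref{weighted}) and (\ref{split}) give
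$$\ve^2q'+6\int\phi_Ru_t^2\,dx=F_R(u-b)+2\Big(b-\frac\kappa{|t|}\Big)M_R+\frac{2\kappa}{|t|}(M_R+h')+\frac{2\kappa}{t^2}h.$$
Since $R^6=\ve^2\ve^{2/5}$, this proves $(a)$.

By Theorem \ref{decay}$b$ and $\delta\le C$,
$$\int_I\int\phi_Ru_t^2\le9\ve^2\delta_0^2+C(\delta_0^2+\ve^2)\,\ve^2\int_{3\ve}^{2R}\frac{dr}r+CR^8,$$
which gives $(b)$. Item $(c)$ follows from the bound on $h$ and
$$\int_{K\ve\le r\le2R}\big(r^2|e|+u^2\big)dx\le C\int_{K\ve}^{2R}(\ve^2r^{-4}+1)^2r^5dr\le C(\ve^2K^{-2}+R^6).$$
For $(d)$, use (\ref{lip}) to move to the point $\ve^{1/4}\mathbf n$, at a cost of $C\ve^{1/4}$. At that point, Theorem \ref{decay}$b$ gives $\int_I|u_t|\,dt\le C\delta$.
\end{proof}

\begin{lemma}\label{limits}
Let $(I_k,\Lambda_k)$ be admissible pairs, and let $t_k\in I_k$ tend to $0$.

$(a)$ If $\ve_k\to0$, then $\xi_k\to0$.

$(b)$ Suppose that $\ve_k\le1/L\le10^{-3}$ and $\Lambda_k^2=o(|t_k|)$, and let $(U,\nu)$ be the profile along a subsequence of $(t_k,\Lambda_k)$. Along that subsequence,
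$$\Big|q(t_k)-\int r^2d\nu\Big|+\Big|m(t_k)-\int|U|U\,dx\Big|\le CL^{-2/5}+o(1).$$
\end{lemma}

\begin{proof}
$(a)$ We claim that $\ell_k^2\big(u(\ell_k\,\cdot\,,t)-\kappa/|t|\big)\to0$ in $L^2_{loc}(\R^6\setminus\{0\})$, uniformly for $t\in I_k$. Along a subsequence with $\ell_k^2/|t_k|$ bounded below, this is Proposition \ref{tangent}. If instead $\ell_k^2=o(|t_k|)$, take a static limit along $(t_k,\ell_k)$. Lemma \ref{moment}$a$ applies for every $\gamma>0$, so $U=0$, and the claim holds again. By (\ref{lip}), these functions are uniformly Lipschitz on $\{\ve_k^{2/5}\le r\le1\}$. They therefore tend to zero uniformly there.

$(b)$ Apply Proposition \ref{box}$c$ with $K=\sqrt L$, and pass to the limit using Lemma \ref{static}$b$. By Lemma \ref{moment}$a$, the region $r\ge K$ contributes $O(K^{-2})$ to the two limiting integrals.
\end{proof}

Until the end of the proof of Theorem \ref{technical}, assume that $\lambda(t)>0$ for all $t<0$. Let $\sigma_+\ge0$ and $\sigma_-\in\R$ be numbers such that every profile satisfies
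\begin{equation}\label{sigmas}
\sigma_-\int r^2d\nu\le-12\kappa\int|U|U\,dx\le\sigma_+\int r^2d\nu.
\end{equation}
By Proposition \ref{sharp}, we may always take $\sigma_\pm=\pm\frac54|\kappa|$.

Given $0<\beta<1$ and a large integer $i$, let $\tau_i$ be the last time at which $\mu\ge\beta^i$. The sequence $\tau_i$ is nondecreasing and tends to $0$, and
\begin{equation}\label{taui}
\lambda(\tau_i)=\mu(\tau_i)\ge\beta^i,\qquad\qquad\lambda(t)\le\beta^i\quad(t>\tau_i).
\end{equation}

\begin{prop}\label{harmonic}
Let $\sigma>\sigma_+$, and choose $\beta$ so small that
\begin{equation}\label{beta}
C_0\beta^{2-2\sigma_+/\sigma}<c_0.
\end{equation}
There exists $c>0$ such that, for each large $i$, either $|\tau_{i+1}|^\sigma\le\beta|\tau_i|^\sigma$ or
$$\omega([\tau_i,\tau_{i+1}])\ge\frac ci.$$
\end{prop}

\begin{proof}
Suppose not. Then, along a sequence $i\to\infty$,
\begin{equation}\label{contra}
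|\tau_{i+1}|>\beta^{1/\sigma}|\tau_i|,\qquad\qquad i\,\Omega_i\to0,\quad\text{where }\Omega_i=\omega([\tau_i,\tau_{i+1}]).
\end{equation}
Put $\Lambda=\mu(\tau_i)$ and $D=\tau_{i+1}-\tau_i$. By (\ref{subparabolic}), $\Lambda^2=o(|\tau_{i+1}|)$. By (\ref{taui}), $\lambda(t)\le\beta\Lambda$ for $t>\tau_{i+1}$. Lemma \ref{moment} therefore shows that profiles satisfy
\begin{equation}\label{ends}
\int r^2d\nu\ge c_0\ \text{ along }(\tau_i,\Lambda),\qquad\int r^2d\nu\le C_0\beta^2\ \text{ along }(\tau_{i+1},\Lambda).
\end{equation}
These profiles are different, by (\ref{beta}), so $D/\Lambda^2\to\infty$.

Fix $L\ge10^3$. Below, constants may depend on $\beta$ and $\sigma$ but not on $L$ or $i$, and $o(1)$ refers to $i\to\infty$ with $L$ fixed. Put
$$\alpha=\frac{\beta^{1/\sigma}}{256},\qquad d_j=(1-\alpha)^jD,\qquad I_j=[\tau_i+d_{j+1},\tau_i+d_j],\qquad\ell_j^2=|I_j|=\alpha d_j.$$
Let $N$ be the last index with $\ell_N\ge L\Lambda$, and let $t_*=\tau_i+d_{N+1}$. Then $N\to\infty$, and $t_*-\tau_i\le CL^2\Lambda^2$. The intervals $I_0,\dots,I_N$ partition $[t_*,\tau_{i+1}]$. Each pair $(I_j,\Lambda)$ is admissible, and we mark its associated quantities with the index $j$. The intervals $I_j^*$ lie in $[\tau_i,\tau_{i+1}]$ and have bounded overlap. Since $\Lambda\ge\beta^i$, we have
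\begin{equation}\label{count}
N\le C\log\frac{\ell_0}\Lambda\le Ci,\qquad\qquad\sum_{j=0}^N\ve_j^{1/4}\le CL^{-1/4}.
\end{equation}

\emph{Step 1: the dissipation.} By Proposition \ref{box}$b$ and Lemma \ref{morrey}$b$,
\begin{equation}\label{dissum}
\sum_{j=0}^N\Lambda^{-2}\int_{I_j}\int\phi_{R_j}u_t^2\le C\Big(\Omega_i+\frac{\Lambda^2}{|\tau_i|}\Big)\log\frac{\ell_0}\Lambda+\frac CL\le\frac CL+o(1).
\end{equation}
For the term containing $\Omega_i$, we used (\ref{contra}) and (\ref{count}). For the other, we used $\ell_0^2\le|\tau_i|$ and $\Lambda^2=o(|\tau_i|)$.

\emph{Step 2: the constant mode.} We have $\ell_j^2\le(1-\alpha)^j|\tau_{i+1}|$. Hence Lemma \ref{morrey}$b$ gives
$$\delta_j\le C\omega(I_j^*)^{1/2}+C(1-\alpha)^j,$$
where $\delta_j$ denotes the quantity $\delta$ of the pair $(I_j,\Lambda)$. The oscillation of $\ell_j^2/|t|$ over $I_j$ is also at most $(1-\alpha)^j$. The intervals $I_j$ and $I_{j-1}$ share an endpoint, and $R_j\le R_{j-1}\le2R_j$. Proposition \ref{box}$d$ therefore yields
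$$\xi_j\le(1-\alpha)\xi_{j-1}+C\big(\omega(I_j^*)^{1/2}+(1-\alpha)^j+\ve_j^{1/4}\big).$$
Fix $j_0$, sum over $j_0<j\le N$, and apply the Cauchy-Schwarz inequality:
\begin{equation}\label{xisum}
\alpha\sum_{j=j_0+1}^N\xi_j\le\xi_{j_0}+C\sqrt{N\Omega_i}+C(1-\alpha)^{j_0}+CL^{-1/4}.
\end{equation}
Here $N\Omega_i\to0$. For each fixed $j$ we have $\ve_j\to0$, so $\xi_j\to0$ by Lemma \ref{limits}$a$. Since $j_0$ is arbitrary, we conclude that
\begin{equation}\label{xitotal}
\sum_{j=0}^N\xi_j\le CL^{-1/4}+o(1).
\end{equation}

\emph{Step 3: integration.} Define $q$ and $m$ on $[t_*,\tau_{i+1}]$ piecewise, using the pair $(I_j,\Lambda)$ on $I_j$. Apply Proposition \ref{box}$c$ on both $I_j$ and $I_{j-1}$, with $K\Lambda=R_j$. This shows that $q$ jumps by at most $C\ve_j^{2/5}$ at their common endpoint.

Lemma \ref{limits}$b$ applies to any choice of times in $[t_*,\tau_{i+1}]$. Together with (\ref{sigmas}), it gives
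$$12\kappa m+\sigma_+q\ge-CL^{-2/5}-o(1)$$
uniformly on this interval. Let $\psi(t)=(\tau_i/t)^{2\sigma_+}$, so that $1\le\psi\le\beta^{-2\sigma_+/\sigma}$ and
\begin{equation}\label{factor}
(\psi q)'=\psi\Big(q'-\frac{24\kappa}{|t|}m\Big)+\frac{2\psi}{|t|}\big(12\kappa m+\sigma_+q\big).
\end{equation}
Integrate over each $I_j$ using Proposition \ref{box}$a$, and sum. By (\ref{contra}), $\int dt/|t|\le C$ over the whole interval. From (\ref{count}), (\ref{dissum}), and (\ref{xitotal}), we obtain
$$(\psi q)(\tau_{i+1})\ge(\psi q)(t_*)-CL^{-1/4}-o(1).$$
The profiles along $(t_*,\Lambda)$ and $(\tau_i,\Lambda)$ coincide. So (\ref{ends}) and Lemma \ref{limits}$b$ give, as $i\to\infty$,
$$C_0\beta^{2-2\sigma_+/\sigma}\ge c_0-CL^{-1/4}.$$
For large $L$, this contradicts (\ref{beta}).
\end{proof}

\begin{thm}\label{technical}
Assume that $\lambda(t)>0$ for all $t<0$, and let $\sigma_+\ge0$ and $\sigma_-$ satisfy (\ref{sigmas}). Then
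$$\max\{\sigma_-,\tfrac12\}\le\liminf_{t\to0}\frac{\log\lambda(t)}{\log|t|}\le\limsup_{t\to0}\frac{\log\lambda(t)}{\log|t|}\le\sigma_+.$$
In particular, (\ref{sigmas}) cannot hold with $\sigma_+=0$.
\end{thm}

\begin{proof}
Let $\sigma>\sigma_+$, and take $\beta$ as in Proposition \ref{harmonic}. Let $\mathcal B$ be the set of indices for which $|\tau_{i+1}|^\sigma>\beta|\tau_i|^\sigma$. Since $\omega$ is finite, $\sum_{i\in\mathcal B}1/i<\infty$. By Kronecker's lemma, $\mathcal B$ has density zero. Hence $|\tau_i|^\sigma\le\beta^{i-o(i)}$. For $\tau_i<t\le\tau_{i+1}$, it follows that
$$\lambda(t)\ge\beta^{i+1}\ge|\tau_i|^{\sigma+o(1)}\ge|t|^{\sigma+o(1)}.$$
This proves the last inequality.

The lower bound $\frac12$ follows from (\ref{subparabolic}). It remains to consider $0<\sigma<\sigma_-$. Choose $\beta$ so small that
$$P:=\tfrac12\beta^{-1/\sigma}>1,\qquad\qquad P^{2\sigma_-}c_0\beta^2>C_0.$$
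We claim that $|\tau_{i+1}|^\sigma\ge\beta|\tau_i|^\sigma$ for all large $i$. Suppose that this fails along a sequence. Put $t_*=P\tau_{i+1}$ and $\Lambda=\beta^i$. Then $|t_*|\le|\tau_i|/2$, and $\Lambda\le\mu(\tau_{i+1})/\beta=o(\sqrt{|\tau_{i+1}|})$.

Divide $[t_*,\tau_{i+1}]$ into a fixed number of equal intervals, of length at most $|\tau_{i+1}|/256$. By (\ref{taui}), each forms an admissible pair with $\Lambda$. They have the same radius $R$, so $q$ is continuous. Also $\ve\to0$, and hence $\xi\to0$. Lemma \ref{limits}$b$ now applies with every $L$, and gives $12\kappa m+\sigma_-q\le o(1)$ uniformly. Together with Lemma \ref{moment}, it also gives
$$q(t_*)\le C_0+o(1),\qquad q(\tau_{i+1})\ge c_0\beta^2-o(1).$$
Integrate (\ref{factor}), with $\sigma_-$ in place of $\sigma_+$ and $\psi=(t_*/t)^{2\sigma_-}$. This time the dissipation term in Proposition \ref{box}$a$ has a favorable sign and can be dropped. We obtain $P^{2\sigma_-}c_0\beta^2\le C_0$, contrary to the choice of $\beta$.

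The claim implies $\beta^i\le C|\tau_{i+1}|^\sigma$. Hence $\lambda(t)\le C|t|^\sigma$ for $\tau_i<t\le\tau_{i+1}$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
Suppose first that $\lambda(t)=0$ for some $t<0$. Letting $\Lambda\to0$ in Theorem \ref{decay}$a$, we see that $w$ and $\nabla w$ are bounded on $\{|y|\le\frac1{16}\}$ for large $s$. Proposition \ref{tangent} and (\ref{tails}) then give
$$\Theta=\tfrac16\kappa^2\LA1\RA=\tfrac{32}3\pi^3\kappa^2<E(W).$$
By Lemma \ref{density}, $\kappa\ne0$ and the origin is not a Type II point. The Theorem holds in this case.

Suppose now that $\lambda(t)>0$ for all $t<0$. Apply Theorem \ref{technical} with $\sigma_\pm=\pm\frac54|\kappa|$. It shows that $\kappa\ne0$ and $\lambda(t)\ge|t|^{5/4+o(1)}$. Together with (\ref{subparabolic}), this proves $(a)$ and $(b)$.

For $(c)$, let $u$ be radial. In any static limit, $\nu$ is rotationally invariant and so has no atoms away from the origin. The convergence is therefore locally $C^1$ on $\R^6\setminus\{0\}$. The steady state $U$ is regular \cite{BK} and radial. By ODE uniqueness, it is zero or a rescaling of $\pm W$. Note that $r^2W$ increases to its maximum value $6$, and has negative derivative thereafter.

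Consider a static limit along $(t_k,\mu(t_k))$, where $\mu(t_k)>0$. It has $r^2|U|=\frac14$ at $r=1$, and $r^2|U|\le\frac14$ for $r\ge1$. Hence $\partial_r(r^2|U|)<0$ at $r=1$. It follows that, for all $t$ near $0$ with $\mu(t)>0$,
$$\partial_r(r^2|u|)<0\qquad\text{at }r=\mu(t).$$
At such times $\mu$ is lower semicontinuous, hence continuous, so the set $\{\mu>0\}$ is open near $t=0$. It is also closed, since $\mu$ is upper semicontinuous and $\mu(t)^2\|u(t)\|_{L^\infty}\ge\frac14$ on this set. Therefore $\mu$ is positive and continuous for all $t$ near $0$, and $u(\mu(t)\mathbf n,t)$ has a constant sign $\iota$.

If a profile has $U\ne0$, then $\max r^2|U|=6$. So $\mu(t_k)/\Lambda_k$ stays in a compact subset of $(0,1]$, and $U$ has sign $\iota$. By the equality case of Proposition \ref{sharp}, every profile thus satisfies
$$-12\kappa\int|U|U\,dx=-\frac54\kappa\iota\int r^2d\nu.$$
If $\iota=\kappa$, then (\ref{sigmas}) would hold with $\sigma_+=0$, which is impossible. Hence $\iota=-\kappa$, and Theorem \ref{technical} applies with $\sigma_-=\sigma_+=\frac54$.
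\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first show that there is a blowup point. Comparison with the ODE gives $|t|\,\|u(t)\|_{L^\infty}\ge1$ for all $t<0$. Choose $(x_k,t_k)$ with $t_k\to0$ and $|t_k||u(x_k,t_k)|\ge\frac12$. The function $u(-2)$ lies in $L^3$ and is bounded in $C^2$, so it tends to zero at infinity together with its gradient. By monotonicity, $\E_z<\eta_0$ at all scales when the center $z$ is sufficiently far out. Lemma \ref{pick} now shows that $x_k$ is bounded. Any limit point $a$ is a blowup point.

Let $w$ be centered at $(a,0)$. By Theorem \ref{structure}$a$, for every $Y>1$,
$$\liminf_{t\to0}\int|u|^3dx\ge\lim_{s\to\infty}\int_{1\le|y|\le Y}|w|^3dy=|B_Y\setminus B_1|.$$
Hence $\|u(t)\|_{L^3}\to\infty$. Next, Proposition \ref{tangent}, (\ref{weq}), and (\ref{ut}) show that $t^2u_t\to\kappa=\pm1$ uniformly on $\{1\le|y|\le2\}$. This region has volume $c|t|^3$ in the $x$ variable. So for every $\ell>0$, and $t$ near $0$,
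\begin{equation}\label{diverge}
\int_{B_\ell(a)}u_t^2\,dx\ge\frac c{|t|},
\end{equation}
which is not integrable in time.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
Part $(a)$ follows from Theorem \ref{main}, the embedding $\dot H^1\subset L^3$, and the energy identity $\frac d{dt}E(u)=-\int u_t^2\,dx$.

For $(b)$, let $u_0^k\to u_0$ in $L^3$. By the local theory \cite{We,BC,QS}, $\liminf T(u_0^k)\ge T(u_0)$, and $u^k\to u$ uniformly on $\R^6\times J$ for each compact $J\subset(0,T(u_0))$. By interior estimates, the first derivatives converge as well.

Suppose that $T(u_0^k)\ge T'>T(u_0)$ along a subsequence. Take $T'$ close to $T(u_0)$, and rescale $(0,T')$ to $(-4,0)$. Then $u$ blows up at a time $-\ell^2$ with $0<\ell\le\frac12$; let $a$ be a blowup point. The functions $u^k(-2)$ are bounded in $C^1$, so Lemma \ref{morrey}$b$ gives
$$\int_{-1/2}^{-\ell^2}\int_{B_\ell(a)}(\partial_tu^k)^2\le C$$
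uniformly in $k$. By Fatou's lemma, the same bound holds for $u$. This contradicts (\ref{diverge}), applied at the blowup time of $u$.
\end{proof}

\end{document}
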